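\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{quest}[equation]{Question}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\QI}{QI}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cc}{\mathfrak c}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\begin{document}

\title[Quasi-isometric rigidity of hyperplane complements]
{Quasi-isometric rigidity of real hyperbolic hyperplane complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed orientable real hyperbolic manifold of dimension $n>3$ whose injectivity radius and spectral gap are bounded below. Let $S$ be a totally geodesic submanifold of codimension two with a collar whose width is a large multiple of $\log\log\vol(M)$. We prove that $\pi_1(M\setminus S)$ has finite index in its quasi-isometry group, so that it is quasi-isometrically rigid. The hypotheses hold in all sufficiently deep prime level congruence covers of any connected pair $(M,S)$, arithmetic or not. For these covers this answers a question of Belegradek.
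\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected real hyperbolic $n$-manifold, let $S$ be a nonempty, possibly disconnected, closed totally geodesic submanifold of codimension two, and put $G=\pi_1(M\setminus S)$. Belegradek~\cite{Bel} showed that $G$ is relatively hyperbolic with boundary $S^{n-1}$ and obeys a version of Mostow rigidity, and he asked whether $G$ is quasi-isometrically rigid \cite[Question 1.6]{Bel}. For $n=3$ the group $G$ is a nonuniform lattice, and the answer is given by Schwartz's theorem~\cite{Sch}. For $n>3$ it is not a lattice, its peripheral subgroups are nonamenable, and its boundary has no evident structure in which a quasi-isometry could be differentiated. As far as we know, no case with $n>3$ has been settled in the literature.

Write $\QI(G)$ for the group of self-quasi-isometries of $G$ modulo bounded distance.

\begin{thm}\label{main}
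For every $n>3$ and $a>0$ there is $C_0$ with the following property. Suppose that $M$ is orientable, that its injectivity radius and first nonzero Laplace eigenvalue are at least $a$, and that the normal injectivity radius $R$ of $S$ satisfies
\[
R\ge C_0\log\log(10+\vol M).
\]
Then\newline
\textup{(1)} $G$ has finite index in $\QI(G)$;\newline
\textup{(2)} every self-quasi-isometry of $G$ is at bounded distance from an automorphism of a finite index subgroup;\newline
\textup{(3)} every finitely generated group quasi-isometric to $G$ has a finite normal subgroup whose quotient is commensurable to $G$.
\end{thm}

In congruence covers $R$ grows like $\log\vol M$, which is much more than we need. Hence every connected pair has finite covers for which Belegradek's question has a positive answer.

\begin{cor}\label{covers}
Let $M_0$ be any closed real hyperbolic manifold of dimension $n>3$, and let $S_0$ be a closed connected immersed totally geodesic submanifold of codimension two. For all large primes $q$, each connected lift $S_q$ of $S_0$ to the congruence cover $M_q$ is embedded, and $\pi_1(M_q\setminus S_q)$ satisfies \textup{(1)--(3)}.
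\end{cor}

The covers $M_q$ are defined in Appendix~\ref{app:covers}; arithmeticity is not required.

The main step is to show that all elements of $\QI(G)$ have representatives with the same constants. We construct on the boundary sphere a local energy $E$, homogeneous of a critical degree $Q$, which each quasi-isometry distorts by a bounded factor. We then show that a harmonic function of this energy sends positive flux through individual parabolic points. For suitable small $\tau$, about $E\tau^{-Q}$ of these points carry flux at least $\tau^{Q-1}$. A quasi-isometry that multiplied the energy by $\lambda$ would also multiply each flux by $\lambda$. Counting the parabolic points before and after gives $\lambda^{Q/(Q-1)}\le C\lambda$, which bounds $\lambda$. The hypotheses on $M$ and $S$ are used to show that, away from the parabolic points visible at a given scale, $E$ is close to the Euclidean energy.

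The closest earlier rigidity theorems concern patterns in $\HH^n$~\cite{Sch,Bis} and hyperbolic manifolds with geodesic boundary~\cite{Fri,BKM}. They rely on the conformal structure of the round sphere. Mj~\cite{Mj} treated groups of \emph{uniform} pattern-preserving quasi-isometries in variable curvature, and our last step follows his use of Yang's theorem. For recent work on related manifolds see~\cite{SiV,CLMM}.

Several ingredients adapt known ideas. Rigidity through analysis at a critical exponent goes back to Bourdon--Pajot~\cite{BP1}, and invariants obtained by summing over peripheral sets appear in Bonk--Merenkov~\cite{BM}. Our energy is a limit, in the spirit of~\cite{BBM}, of Besov-type energies~\cite{BP2}; compare the energies on carpets in~\cite{KZ,MS}. Proposition~\ref{loewner} is a form of the combinatorial Loewner property of~\cite{BK}. Lemma~\ref{flat} follows the method of Avellaneda--Lin~\cite{AL}, and Lemma~\ref{cacc}(3) is a version of Cheeger's asymptotic minimality~\cite{Che}.

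We do not settle Belegradek's question for every pair, and the following remains open.

\begin{quest}
Does Theorem~\ref{main} hold with no assumption on the collar of $S$? Does it hold when $M$ has cusps?
\end{quest}

{\bf Structure of the paper.}
Section~\ref{sec:cubes} sets up coordinates on the boundary. The energy is built in Sections~\ref{sec:crit}--\ref{sec:harm}. Flux is produced in Section~\ref{sec:flux} and counted in Section~\ref{sec:count}. Theorem~\ref{main} is proved in Section~\ref{sec:proof}. Appendix~\ref{app:equi} recalls effective equidistribution, and Appendix~\ref{app:covers} proves Corollary~\ref{covers}.

\section{Cubes in the boundary sphere}\label{sec:cubes}

Put $k=n-1$. A constant is \emph{absolute} if it depends only on $n$ and $a$. The letters $C,c$ and the symbols $\lesssim$, $\approx$, $O(\cdot)$ refer to positive absolute constants unless they carry a subscript. A subscript $M$ allows dependence on $(M,S)$. By increasing $C_0$ we make $R$ as large as needed.

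\subsection*{The cusped metric}
By \cite[Sections 3--4]{Bel} there is a complete metric on $M\setminus S$ of the form $dr^2+v(r)^2d\theta^2+h(r)^2\mathbf h_{n-2}$ near $S$, with $v=h=e^r$ for $r\ll0$, which is the hyperbolic metric outside $\{r<1\}$. We fix $v,h$ once and for all. The universal cover $Y$ has curvature at most $-\alpha^2$ for an absolute $\alpha\in(0,1]$, and $Z=\partial Y$ is a $k$-sphere.

For a large absolute constant $L$, chosen below, the preimage of $\{r<L\}$ is a union of horoballs $H_P$, centered at the parabolic points $P\in\cP\subset Z$. Let $Y_0$ be their complement, and fix $o\in Y_0$. Each $\partial H_P$ has coordinates in
\[
\Omega=\R\times\HH^{n-2},\qquad\text{with the metric }d\theta^2+\mathbf h_{n-2}.
\]
Projection along geodesics from $P$ gives a map $\pi_P$ to $\Omega$, which is a homeomorphism on $Z\setminus\{P\}$. Put $\angle_P(z,z')=d_\Omega(\pi_Pz,\pi_Pz')$.

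We use the following consequences of the curvature bound without comment. Projection onto a closed convex set contracts lengths at distance $d$ by $O(e^{-\alpha d})$. If the ends of a geodesic have projections a definite distance apart, the geodesic passes within bounded distance of both projections. A geodesic spends bounded time within bounded distance of a horosphere.

The peripheral subgroups of $G$ are virtually products of two infinite groups. By~\cite{DS} (see also~\cite{BDM}), a quasi-isometry of $G$ therefore permutes their cosets, up to an error that depends only on its constants. Extending it over the horoballs so as to preserve $r$ gives a quasi-isometry of $Y$; compare~\cite{HH}. Thus $\QI(G)$ acts on $Z$, preserving $\cP$. Bounded neighborhoods of distinct horospheres have uniformly bounded intersections, so a quasi-isometry that fixes $\cP$ pointwise is trivial in $\QI(G)$.

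\subsection*{Frames and cubes}
Write $\HH^n=\R^k\times(0,\infty)$ and $I_0=[-\frac12,\frac12]^k$. A \emph{frame} of $M$, or of the hyperbolic part of $Y$, is a germ at $(0,1)$ of an orientation preserving isometry from $\HH^n$. A frame $g$ determines a covering $\HH^n\to M$. The preimage of $S$ consists of planes at mutual distances at least $2R$. We call their boundaries $\Sigma\subset\R^k\cup\{\infty\}$ simply \emph{spheres}.

Cubes $J\subset\R^k$ are closed and have arbitrary oriented axes. We write $s(J)$ for the side, $tJ$ for the concentric dilate, and $J^\circ$ for the interior. The similarity $I_0\to J$ turns $g$ into a frame $g_J$ of $M$.

\begin{lem}\label{equi}
There is $T\ge R$ with $T\lesssim R+\log(10+\vol M)$ such that the following holds. Let $J(y)$ be the cubes centered at $y\in I_0$, with fixed axes and a fixed side $\le e^{-T}$. For every frame $g$ and every Lipschitz function $\phi$ on the frame bundle of $M$, the integral $\int_{I_0}\phi(g_{J(y)})\,dy$ differs from the mean of $\phi$ by at most $e^{-R}(10+\vol M)^{-1}(\sup|\phi|+\operatorname{Lip}\phi)$.
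\end{lem}

This is proved in Appendix~\ref{app:equi}. By the hypothesis on $R$, we may assume that $T\le e^{cR}$ for any prescribed absolute $c$.

Fix a large absolute constant $\La$, and let $\mu(J)$ be the supremum of $\diam\Sigma/s(J)$ over the spheres meeting $(\La J)^\circ$. Call $J$ \emph{regular} if $\mu(J)\le1/\La$, and \emph{clear} if $\mu(J)\le e^{-R/2}$. The distance formula in $\HH^n$ gives three facts.
\begin{itemize}
\item If $(y,s)$ is within distance $d$ of the plane bounded by $\Sigma$, then $\dist(y,\Sigma)\lesssim e^ds$ and $\diam\Sigma\gtrsim e^{-d}s$.
\item $\La J$ meets at most one sphere of diameter $\ge e^{-3R/4}s(J)$.
\item Spheres with diameters in $[s,2s]$ are $\gtrsim e^Rs$ apart.
\end{itemize}

Let $g$ be a frame of $Y$ for which $I_0$ is regular. Then $g$ extends to an isometric embedding of the convex set $O=\{(y,s):s\ge1,\ |y|^2+s^2\le100k\}$. Following the downward normal rays in $Y$ from $5I_0\times\{1\}$ embeds $5I_0$ in $Z$. We use this embedding as a coordinate chart; its inverse is projection onto $O$. The image $I$ of $I_0$, together with its frame, is a \emph{regular cube in $Z$}.

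A regular cube $J$ with $5J\subset5I$ is \emph{admissible} if the vertical segments over $5J$ between the heights $s(J)$ and $1$ stay at distance $>1$ from the planes. Then $g_J$ is a frame of $Y$, and its chart is a restriction of the chart of $g$. We say that a point is \emph{behind} $I$ if it lies on no downward ray over $4I$. Rays from such a point to $3I$ pass within distance $C$ of the base point of $g$.

Choose $L$ so large that for each frame based in $Y_0$ the cubes $tI_0$, $1\le t\le1000$, are regular.

\begin{lem}\label{charts}
\textup{(1)} If two frames with regular cubes are $\delta$-close, $\delta$ is small, and one of the cubes has $\mu\le\delta^{1/\alpha}$, then their coordinates on $2I$ differ by $O(\delta)$.\newline
\textup{(2)} For $x\in Y_0$ with $d(o,x)\ge10$, let $I_x$ be the cube of a frame at $x$ whose downward direction points away from $o$. Then $I_x$ contains the shadow from $o$ of $B(x,c)$, and $100I_x$ lies in the shadow of $B(x,C)$. If $100I_{x'}$ meets $100I_x$ and $d=d(o,x')-d(o,x)$ is large, then $100I_{x'}$ has diameter $O(e^{-\alpha d})$ in the coordinates of $I_x$.\newline
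\textup{(3)} For $x\in\partial H_P$, let $I_x^P$ be the cube of a frame at $x$ whose downward direction points away from $P$. It is clear, $\pi_P(I_x^P)$ contains a $c$-ball about $\pi_Px$, and $\pi_P(4I_x^P)$ has diameter $O(1)$.\newline
\textup{(4)} Let $x_P$ be the point on the ray from $o$ to $P$ at a large absolute distance before $H_P$, and put $J_P=I_{x_P}$. This is defined for all but at most one $P$. The cube $J_P$ contains the shadow of $H_P$, and hence every $z$ with $\angle_P(o,z)\ge C$.
\end{lem}

\begin{proof}
Let $\mu(I)\le\mu\le1/\La$. Consider a ray that starts within distance $1$ of $5I_0\times\{1\}$, and whose model in $\HH^n$ ends at $y\in4I_0$. It follows the model down to height $O(\mu)$. The rest of the ray has a projection to $O$ of length $O(\mu^\alpha)$. So its endpoint has coordinate $y+O(\mu^\alpha)$. This gives (1) and the inner inclusions in (2) and (3).

The outer inclusions and the diameter bound follow from the properties of projections. In (3), the sphere belonging to $P$ has radius $e^L$ and misses $\La I_0$, while all other planes are at distance $\ge2R-L$. In (4), a ray from $o$ that meets $H_P$ enters it within distance $C$ of the projection of $o$. So it passes through $B(x_P,c)$.
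\end{proof}

\begin{lem}\label{annulus}
Let $I$ be regular. One of the sets $\partial(\frac54I)$, $\partial(\frac74I)$ is covered by $O(1)$ cubes $\frac14I'$, where each $I'$ is clear and admissible, $s(I')=\La^{-2}$, and $4I'\subset(2I)^\circ\setminus I$.
\end{lem}

\begin{proof}
At most one sphere of diameter $\ge e^{-3R/4}$ meets $\La I$, and its diameter is at most $1/\La$. One of the two sets is at distance $\ge\frac1{10}$ from it.
\end{proof}

\begin{lem}\label{whitney}
Let $\mu(I)\le\mu$, where $\mu\ge e^{-R/2}$ is small, and let $\exp(-e^{R/2})\le\tau\le\mu$. With $\Sigma$ ranging over the spheres that meet $(\La I)^\circ$, put
\[
\theta_\tau(y)=\max\Big(\tau,\ \sup_\Sigma\big(\La^3\diam\Sigma-\La^{-3}\dist(y,\Sigma)\big)\Big)\lesssim\mu .
\]
\textup{(1)} The spheres of diameter $\ge e^{-R}\tau$ satisfy $\sum(\diam\Sigma)^k\lesssim\mu^k$.\newline
\textup{(2)} Small cubes centered at $y\in3I$ with side $\ge\theta_\tau(y)$ are admissible. There is a cover of $3I$ by such cubes of side $\theta_\tau(y)$, called Whitney cubes, whose bounded dilates have bounded overlap. Those of side $>2\tau$ have total volume $O(\mu^k)$.\newline
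\textup{(3)} Let $\nu\ge\mu$ be small. Call a cube $J$ of side $\tau$ \emph{$\nu$-good} if all concentric cubes with sides in $[\tau,1/k]$ have $\mu\le\nu$. The centers in $3I$ of the other cubes fill volume $O((\mu/\nu)^k)$. If $J$ is $\nu$-good, it is admissible, and $\theta_{\tau'}\lesssim\tau'+\nu\tau$ on $5J$ for every $\tau'$.
\end{lem}

\begin{proof}
There are $O(1+(e^Rs)^{-k})$ spheres with diameter in $[s,2s]$. Summing over dyadic $s\le\mu$ gives (1).

If $s(J)\ge\theta_\tau(y)$, the definition of $\theta_\tau$ gives $\mu(J)\le2\La^{-3}$. The same holds for the larger concentric cubes up to side $1/k$, so $J$ is admissible. The function $\theta_\tau$ is $\La^{-3}$-Lipschitz, and it exceeds $\tau$ only within $O(\diam\Sigma)$ of a sphere as in (1). This gives (2).

A sphere can spoil goodness only within distance $O(\nu^{-1}\diam\Sigma)$ of it, and only if $\diam\Sigma\ge\nu\tau$. Finally, a sphere at small distance $D$ from a good cube has diameter $O(\nu\max(\tau,D))$. This gives (3).
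\end{proof}

\begin{lem}\label{stop}
For each large $j$ there is a $c$-separated set of points $x\in Y_0$ with $d(o,x)\ge j$ such that the cubes $I_x^\circ$ cover all of $Z$ except finitely many parabolic points, and the cubes $4I_x$ have overlap $O(1)$.
\end{lem}

\begin{proof}
On each ray from $o$ take the first point of $Y_0$ at distance $\ge j$, and choose a maximal $c$-separated subset of these points. The first point exists unless the ray ends at the center of one of the finitely many horoballs meeting $B(o,j)$.

Suppose that a ray passes near a chosen point. Then it does so either near time $j$, or near the boundary of a horoball that is close to the ray at time $j$. There is at most one such horoball, so the overlap is bounded.
\end{proof}

For each $P$ fix a net in $\partial H_P$ whose cubes $I_x^P$ cover $Z\setminus\{P\}$. Let $|x|$ denote distance in $\Omega$ from a chosen center. Since $n>3$, the space $\Omega$ has positive Cheeger constant. Hence, for $p\in[k,k+1]$, a function on the net that tends to zero at infinity has $\ell^p$ norm bounded by a constant times that of its differences. For $u$ continuous near $P$ and $m_x=\sup_{I_x^P}|u-u(P)|$, cutting off at radius $r$ gives
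\begin{equation}\label{sobolev}
\sum_{|x|\ge r+C}m_x^p\ \lesssim\ \sum_{|x|\ge r}\osc(u;I_x^P)^p+\sum_{r\le|x|<r+C}m_x^p .
\end{equation}

\section{The critical exponent}\label{sec:crit}

Let $B_o(x,\rho)\subset Z$ be the shadow from $o$ of the closed ball $B(x,\rho)$. It is path connected. For $x\in Y_0$ and $1\le\rho\le2$ we call it a \emph{cell}. For $p\in[k,k+1]$ and $u\in C(Z)$ put
\[
E_p(u)=\int_{Y_0}\int_1^2\osc\big(u;B_o(x,\rho)\big)^p\,d\rho\,dx .
\]
Let $E_p(u;U)$ be the part of this integral over the cells contained in $U$. Cells shrink to points as $x$ leaves compact subsets of $Y$.

A ray from $o$ that meets $B(x,\rho_0)$, with $x\in Y_0$, has a point of $Y_0$ at bounded distance from $x$. So the connected set $B_o(x,\rho_0)$ is covered by boundedly many shadows of $\frac12$-balls centered in $Y_0$, and
\begin{equation}\label{cover}
\osc\big(u;B_o(x,\rho_0)\big)^p\le C_{\rho_0}\int_{Y_0\cap B(x,C_{\rho_0})}\osc\big(u;B_o(x',1)\big)^p\,dx' .
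\end{equation}
This has two consequences. First, by stability of quasigeodesics,
\begin{equation}\label{qi}
E_p(u\circ f)\le C_fE_p(u)\qquad(f\in\QI(G)),
\end{equation}
where $C_f$ depends only on $(M,S)$ and the constants of $f$. Second, if $E_p(u)<\infty$, the covers of Lemma~\ref{stop} satisfy
\begin{equation}\label{null}
\sum_x\osc(u;I_x)^p\to0\qquad(j\to\infty).
\end{equation}
In particular, a map $Z\to\R^N$ whose coordinates have finite $E_p$ has an image of zero Hausdorff $p$-measure.

\subsection*{Monotone functions}
A continuous function is \emph{monotone} in an open set $U$ if no component of a set $\{u>t\}$ or $\{u<t\}$ has closure contained in $U$. Such a function obeys the maximum principle.

We use Lebesgue's straightening, as in~\cite{Mos}. Replace $u(z)$ by $\sup_\gamma\min_\gamma u$, where $\gamma$ runs over paths from $z$ to $Z\setminus U$, and then apply the dual operation. The result is continuous, agrees with $u$ off $U$, and is monotone in $U$. Its oscillation on any path connected set is at most that of $u$, so its energy is no larger. Straightening fixes monotone functions and is $1$-Lipschitz for the uniform norm.

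Suppose that $Z\setminus U$ is a finite union of nondegenerate continua on each of which $u$ is constant. Then the straightened function is monotone in every open set that contains none of these continua.

A \emph{bump} for $I$ is a continuous function $Z\to[0,1]$ that equals $1$ on $I$ and $0$ off $2I$. With $I$ ranging over the clear cubes that have $o$ behind them, define
\[
b_p=\sup_I\ \inf_{\psi\text{ bump}}E_p(\psi;3I),\qquad
\kappa_p=\inf_I\ \inf_{u\text{ monotone in }(2I)^\circ}\frac{E_p(u;(2I)^\circ)}{\osc(u;I)^p}.
\]
Covering $I$ by cells of definite size shows that $\kappa_p\gtrsim1$.

Lemma~\ref{annulus} extends both notions to regular cubes $I$ with $o$ behind them. A bump for $I$ is obtained by taking the maximum of bumps for the cubes $I'$ and redefining it to be $1$ inside the covered boundary. For monotone $u$, the maximum principle gives
\begin{equation}\label{levelL}
\kappa_p\osc(u;I)^p\lesssim E_p\big(u;(2I)^\circ\setminus I\big).
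\end{equation}

If all these cubes have bumps of finite $E_p$, then functions of finite $E_p$ are dense in $C(Z)$. Indeed, any two points are separated by a $(k-1)$-sphere that misses $\cP$. Cover this sphere by small cubes $I_x$, argue as above, and apply the Stone--Weierstrass theorem.

\begin{lem}\label{equicont}
Uniformly bounded functions $u_i$ that are monotone in $U$, and for which $E_{p_i}(u_i;U)/\kappa_{p_i}$ is bounded, are equicontinuous at each point of $U$.
\end{lem}

\begin{proof}
A nonparabolic point is surrounded by infinitely many disjoint annuli $(2I_x)^\circ\setminus I_x$. By \eqref{levelL}, the oscillation inside the first $N$ of them is at most a constant times $N^{-1/p_i}$.

At a parabolic point $P$, fix $r_0$ so large that the cubes $4I_x^P$ with $|x|\ge r_0$ lie in $U$ and have $o$ behind them. Let $\delta>0$. By \eqref{levelL} and \eqref{sobolev}, the set $\{|u_i-u_i(P)|>\delta\}$ meets boundedly many of the cubes $I_x^P$. By monotonicity, each of its components reaches the radius $r_0$. So it stays within a radius that does not depend on $i$.
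\end{proof}

\begin{prop}\label{critical}
There is $Q\in[k,k+Ce^{-R/2}]$ such that $b_p<\infty$ for $p>Q$, and $b_p\to\infty$ as $p\downarrow Q$.
\end{prop}

\begin{proof}
Say that $(H_p)$ holds if there are $D<\infty$ and $\vartheta<1$ such that every clear cube $I$ admits at most $D$ clear cubes $I_j$, and weights $\rho_j\ge0$, with these properties.
\begin{itemize}
\item The frames of the $I_j$ are within distance $D$ of the frame of $I$, and the downward rays over $4I_j$ lie in the union of those over $3I$.
\item Each path from $I$ to the complement of $2I$ meets cubes $I_j$ of total weight at least $1$.
\item $\sum(4m\rho_j)^p\le\vartheta$, where $m$ is the overlap of the cubes $3I_j$.
\end{itemize}
This condition is open in $p$ and persists when $p$ increases. By Lemma~\ref{annulus}, to verify it we may use small regular cubes with overlap $O(1)$ and with $\sum\rho_j^p$ sufficiently small.

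Take the Whitney cubes that meet $2I$, for $\mu=e^{-R/2}$ and $\tau=\exp(-e^{R/2})$, with weights $Cs(J)$. Then $\sum\rho_j^p\lesssim\tau^{p-k}+\mu^k$. So $(H_p)$ holds for $p=k+Ce^{-R/2}$. Let $Q$ be the infimum of the $p\ge k$ for which it holds.

{\bf $(H_p)$ implies $b_p<\infty$.}
Consider families of functions $\psi_I$, indexed by the clear cubes, with $1_I\le\psi_I\le1_{2I}$. Given such a family, put
\[
\Phi_I(z)=\inf_\gamma\sum_j\rho_j\sup_\gamma\psi_{I_j},\qquad
\psi_I'=\min\big(1,(2\Phi_I-1)_+\big),
\]
where $\gamma$ joins $z$ to the complement of $2I$. We have $\Phi_I\ge1$ on $I$ and $\Phi_I\le\frac14$ off $2I$. So $\psi\mapsto\psi'$ is an order preserving self-map of a complete lattice, and it has a fixed point. For that family and every path connected set $B$,
\[
\osc(\psi_I;B)\le2\sum_j\rho_j\osc(\psi_{I_j};B).
\]
The supremum of the pointwise oscillations of the $\psi_I$ is therefore at most half of itself, so the $\psi_I$ are continuous.

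For $I$ with $o$ behind it, consider sets of cells in $3I$ of total measure $\le N$. Let $\beta(N)\le N$ be the supremum of the energy of $\psi_I$ over all such $I$ and sets. A cell in $3I$ that meets $2I_j$ and leaves $3I_j$ is centered within distance $C_D$ of the frame of $I$. On every other cell the sum above has at most $m$ nonzero terms. Hence $\beta(N)\le C_D+2^{-p}\beta(N)$, and $b_p<\infty$.

{\bf Blow-up.}
Suppose that $b_{p_i}$ is bounded for some $p_i\downarrow Q$. Straighten nearly optimal bumps in $(2I)^\circ\setminus I$. Lemma~\ref{equicont} and Fatou's lemma give bumps of finite $E_Q$, so functions of finite $E_Q$ are dense. A map close to a coordinate chart has an image with interior, so \eqref{null} forces $Q>k$. We now verify $(H_Q)$, which contradicts openness.

Frames with clear cubes form a compact set modulo $G$, so it suffices to work near one of them. Choose $\psi:Z\to[0,1]$ of finite $E_Q$ that equals $1$ near $I$ and is supported in $(2I)^\circ$. Take the cover of Lemma~\ref{stop} for large $j$. Remove from $[0,1]$ an open set of measure $<\frac12$ that contains $0$, $1$ and the values of $\psi$ at the uncovered points. The preimage of the rest is covered by finitely many cubes $I_x$. By \eqref{null}, these cubes with the weights $2\osc(\psi;I_x)$ are as required.
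\end{proof}

\section{Comparison with the Euclidean energy}\label{sec:homog}

Fix $p_i\downarrow Q$ and a nonprincipal ultrafilter, along which all limits in $i$ are taken. Write $b_i=b_{p_i}$ and $\kappa_i=\kappa_{p_i}$.

A \emph{field} on an open set $U\subset Z$ is a uniformly bounded sequence $w=(w_i)$ in $C(U)$ for which $E_{p_i}(w_i;U)/b_i$ is bounded. Values, suprema and oscillations of $w$ mean the limits of those of $w_i$. A field is monotone, or a bump, if each $w_i$ is.

Place the contribution of each cell to $E_{p_i}(w_i;U)/b_i$ at the endpoint of the ray from $o$ through its center. The limit is a measure $\G[w]$ on $U$. Since $b_i\to\infty$, cells centered in a compact set contribute nothing. Hence $\G[w]$ depends locally on $w$. When several fields are present, we write $\G[w]=|dw|^Qm$ for a common dominating measure $m$, and we omit $m$ from integrals.

\begin{lem}\label{fields}
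\textup{(1)} $|d(w+w')|\le|dw|+|dw'|$ and $|d(F\circ w)|\le\operatorname{Lip}(F)|dw|$. If $0\le\zeta\le1$, then on each open set $V$
\[
|d(\zeta w+(1-\zeta)w')|\le|dw|+|dw'|+\sup_V|w-w'|\,|d\zeta| .
\]
If the fields $w^j$ converge uniformly and $F$ is $C^1$, then $|dF(w^1,\dots,w^l)|\le\sum|\partial_jF|\,|dw^j|$.\newline
\textup{(2)} If $o$ is replaced by points $o_i$ that converge in $Y\cup Z$ to a point outside $\overline U$, then $\G[w]$ is unchanged. In particular, $\G$ is $G$-equivariant.\newline
\textup{(3)} $f_*\G[w\circ f]\le C_f\G[w]$ for $f\in\QI(G)$.\newline
\textup{(4)} Every regular cube has a bump field of mass $O(1)$.
\end{lem}

\begin{proof}
(1) The corresponding inequalities hold for oscillations on small cells. Apply Minkowski's inequality with a continuous weight and pass to the limit. The result then holds for bounded Borel weights, and hence for densities.

(2) Rays from $o$ and from $o_i$ to the same point of $U$ approach each other uniformly. So, for $\delta>0$ and cells in $U$ centered outside a compact set, $B_{o_i}(x,\rho)\subset B_o(x,\rho+\delta)$, and conversely. Shifting $\rho$ by $\delta$ increases the inner integral by at most $\delta\osc(w_i;B_o(x,3))^{p_i}$. Apply \eqref{cover} and let $\delta\to0$.

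Part (3) follows from \eqref{cover}. Part (4) follows from the definition of $b_i$ after translating the cube by $G$ so that $o$ is behind it.
\end{proof}

In the setting of Lemma~\ref{whitney}, take bump fields $\psi_j$ for the Whitney cubes, with centers $y_j$. For a Lipschitz function $h$ on $4I$ define the \emph{rough extension} at scale $\tau$,
\[
\hat h=\sum h(y_j)\psi_j\Big/\sum\psi_j .
\]
On $2I$ it satisfies $|\hat h-h|\lesssim\operatorname{Lip}(h)\theta_\tau$. It is constant wherever $h$ is constant on a $C\theta_\tau$-neighborhood. Since $Q\ge k$, each Whitney cube $J$ has $\G[\hat h](J)\lesssim\operatorname{Lip}(h)^Q\vol J$. The next lemma replaces the constant in this bound by a sharp one.

Put $\tau_1=\exp(-e^{R/4})$. For $\tau_1\le s\le1$ we have $s^{Q-k}=1+O(e^{-R/4})$. Call a monotone field $u$ on $(2I)^\circ$ \emph{tame} if $\osc u\lesssim1$ and
\begin{equation}\label{tame}
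\sum_J\osc(u;J)^Q\lesssim m
\end{equation}
for every family of small cubes $J$ centered in $\frac95I$, with sides at least the value of $\theta_{\tau_1}$ at the center, whose $4$-fold dilates have overlap $m$. A subscript $r$ on a function denotes mollification at scale $r$.

\begin{lem}\label{homog}
For each small $\mu\ge e^{-R/2}$ there is $\cc\in[0,C]$ such that the following hold with $\e=\mu^c$, whenever $\mu(I)\le\mu$ and $1\le t\le\frac32$.\newline
\textup{(1)} If $\|h\|_{C^2(4I)}\le1$, there is a field $w$ on $(2I)^\circ$ with $|w-h|\lesssim\e$ and
\[
\G[w](tI)\le\cc\int_{tI}|\nabla h|^Q+C\e .
\]
\textup{(2)} If $u$ is tame, there is a function $\tilde u$ on $\frac74I$ with $\|\nabla\tilde u\|_Q\lesssim1$, whose value at each point lies between the extreme values of $u$ within distance $C\mu$, such that for small $r\ge\e$
\[
\cc\int_{(t-2r)I}|\nabla\tilde u_r|^Q\le\G[u](tI)+C\e r^{-C}.
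\]
\end{lem}

\begin{proof}
Let $\delta$ be a sufficiently small absolute power of $\mu$, and put $\nu=\delta^{(6k+11)/\alpha}$. For a frame $g$ of $M$, consider the infimum of
\[
\G[w](I'^\circ)+\delta^{-1}\sup_{I'^\circ}|w-y_1|+\delta^{-1}d(g,g')
\]
over the frames $g'$ whose cube $I'$ has $\mu(I')\le\nu$, and over the fields $w$ on $I'^\circ$. By equivariance, the choice of a lift of $g'$ to $Y$ does not matter. If the cube of $g$ itself has $\mu\le\nu$, the rough extension of $y_1$ shows that the infimum is less than an absolute constant $A_0$.

Let $V(g)$ be the minimum of this infimum and $A_0$, and let $\cc$ be the mean of $V$. The function $V$ is $\delta^{-1}$-Lipschitz. Let $K$ be any cube, and place at random a grid of cubes $J$ with prescribed axes and side $\tau=e^{-T}s(K)$. Lemma~\ref{equi} gives
\begin{equation}\label{mean}
\mathbb E\sum_{J\text{ centered in }K}\tau^kV(g_J)=(\cc+O(\delta))\vol K .
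\end{equation}

(1) Fill $tI$, up to volume $O(\delta)$, with cubes $K$ of side $\delta$. On each of them $\nabla h=\xi+O(\delta)$ for a constant vector $\xi$. Choose a grid with first axis along $\xi$ for which the sum in \eqref{mean} is at most its mean. Keep the cubes $J$ that lie in $K$ and are $\nu$-good. They fill all but $O(\delta)$ of the volume.

For a kept cube $J$, rescale a nearly optimal field in the definition of $V(g_J)$ and use Lemma~\ref{charts}(1). This gives a field $w_J$ on $(1-C\delta)J$ with $|w_J-h|\lesssim\delta\tau$ and with mass at most $|\xi|^Q\tau^k(V(g_J)+\delta)$.

Let $\hat h$ be the rough extension at scale $\delta\tau$, and note that $\theta_{\delta\tau}\lesssim\delta\tau$ on $J$. Rough extension also gives a cutoff $\zeta_J$ that is supported in the domain of $w_J$ and equals $1$ on $J$ outside a margin of width $O(\delta\tau)$. Put $w=\zeta_Jw_J+(1-\zeta_J)\hat h$ on each $J$, and $w=\hat h$ elsewhere.

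By Lemma~\ref{fields}(1), $|dw|$ is at most $\sum|dw_J|$ plus an error carried by the margins and the unused part of $tI$. There the $Q$th powers of $|d\hat h|$ and $\delta\tau|d\zeta_J|$ have total integral $O(\delta)$. Minkowski's inequality proves (1).

(2) Let $\tilde u$ interpolate the values of $u$ at the centers of the Whitney cubes for $\tau_1$, using a smooth partition of unity. By \eqref{tame}, $\|\nabla\tilde u\|_Q\lesssim1$.

{\bf Choice of scales.}
Consider scales $\tau_1\le s<\tau<\sigma<\sigma'\le\mu$ related by
\[
\sigma=\mu\sigma',\qquad\tau=e^{-T}\sigma,\qquad s=\delta^{6k+11}\tau .
\]
There is room for $e^{R/8}$ disjoint intervals $[s,\sigma']$. By Plancherel's theorem, applied after a cutoff, the sum of $\|\nabla\tilde u_s-\nabla\tilde u_{\sigma'}\|_2^2$ over these intervals is $O(1)$. Choose an interval whose term is $O(\mu^{1/4})$.

Divide $tI$ into cubes $K$ of side $\sigma$, ignoring those that cross its boundary. On each $K$ let $\xi$ be the mean of $\nabla\tilde u_{\sigma'}$. Then $\|\xi\|_Q\lesssim1$ and
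\[
\sum_K\int_{2K}|\nabla\tilde u_s-\xi|^2\lesssim\mu^{1/4}.
\]
Discard the cubes $K$ with $|\xi|\notin[\delta,\delta^{-1}]$. The integral of $|\xi|$ over them is $O(\delta)$.

In each remaining $K$ place a random grid of side $\tau$ with first axis along $\xi$. For a grid cube $J$, divide $3J$ into \emph{fine} cubes $F$ of side about $s$. Keep $J$ if it lies in $K$, is $\nu$-good, and satisfies
\[
\int_{3J}|\nabla\tilde u_s-\xi|^2\le\mu^{1/8}\tau^k,\qquad
\sum_F\osc(u;CF)^Q\le\delta^{-3Q}\tau^k .
\]
By \eqref{tame}, Lemma~\ref{whitney}(3) and Chebyshev's inequality, the other cubes have expected total volume $O(\delta^{3Q})$.

{\bf The field is nearly affine on each kept cube.}
Let $\ell$ be the affine function with gradient $\xi$ that has the same mean as $\tilde u_s$ on $3J$. All but $O(\delta^{-6Q})$ fine cubes have $\osc(u;CF)\le\delta^3\tau$, and on these $|u-\tilde u_s|\le\delta^3\tau$. By the Poincar\'e inequality, the mean of $|\tilde u_s-\ell|$ on any fine cube is
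\[
O\big((\tau/s)^{k/2}\mu^{1/16}\tau\big)=O(\delta^3\tau).
\]
So $|u-\ell|\lesssim\delta^3\tau$ off the exceptional fine cubes. Since $\delta^{-6Q}s\le\delta^5\tau$, some grid of mesh $\delta^4\tau$ has walls that miss all of them. The maximum principle in the cells of this grid gives $|u-\ell|\lesssim\delta^3\tau$ on all of $J$.

After subtracting a constant and dividing by $|\xi|\tau$, the field $u$ is therefore a competitor for $V(g_J)$. Hence
\[
\G[u](J^\circ)\ge|\xi|^Q\tau^Q\big(V(g_J)-C\delta\big).
\]
Sum over $J$ and use \eqref{mean}. With $\xi$ set to zero on the discarded cubes, we get $\G[u](tI)\ge\cc\int|\xi|^Q-C\delta$. Finally $\nabla\tilde u_r=\xi_r+O(\delta r^{-C})$, and Jensen's inequality proves (2).
\end{proof}

\begin{prop}\label{loewner}
For small $\mu$ we have $\cc\gtrsim1$. Moreover $\lim\kappa_i/b_i\gtrsim1$. Consequently, if $I$ is regular and $w$ is a monotone field on $(2I)^\circ$, then
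\begin{equation}\label{L}
\osc(w;I)^Q\lesssim\G[w]\big((2I)^\circ\setminus I\big).
\end{equation}
\end{prop}

\begin{proof}
Choose clear cubes $I_i$ on which every bump has energy at least $b_i/2$. Translate them by $G$ so that their frames converge to that of a clear cube $I$. The translated base points converge to a point outside $3I$, so Lemma~\ref{fields}(2) applies.

Apply Lemma~\ref{homog}(1) to a multiple of a smooth function that equals $1$ near $I$ and is supported in $\frac54I$. Truncating the resulting field gives bumps for the cubes $I_i$. Hence $\frac12\lesssim\cc+\e$, and $\cc\gtrsim1$.

For the second claim we may assume that $\kappa_i\le b_i$. In the same way, nearly extremal functions for $\kappa_i$ give, after truncation, a monotone field $u$ with values in $[0,1]$. It has mass at most $2\lim\kappa_i/b_i$ on $\frac32I$, and oscillation $1$ on every neighborhood of $I$. It is tame by \eqref{levelL}, applied to slightly enlarged cubes in the coordinates of $I_i$.

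Consider a grid of small absolute mesh $r_0$, and take $\mu\ll r_0$. By \eqref{tame}, only $O(1)$ of its cubes have oscillation $>\frac14$. So some $\partial(tI)$ with $1<t<\frac54$ avoids them. By monotonicity $u$ has oscillation $1$ on $\partial(tI)$. Thus the values of $u$ on two of the grid cubes differ by at least $\frac12$.

It follows that $\int_{(3/2-2r)I}|\nabla\tilde u_r|^Q\gtrsim1$ for an absolute $r\ll r_0$. Lemma~\ref{homog}(2), with a sufficiently small absolute $\mu$, now gives $\lim\kappa_i/b_i\gtrsim1$. Finally, \eqref{L} follows from \eqref{levelL} and equivariance.
\end{proof}

\section{Harmonic functions}\label{sec:harm}

Let $W\subset C(Z)$ be the algebra of uniform limits of fields on $Z$. For $u\in W$ let $E(u)$ be the infimum of the masses of the fields converging to $u$. By Lemma~\ref{equicont} and Proposition~\ref{loewner}, straightened bump fields converge. So every regular cube has a bump in $W$ of energy $O(1)$, rough extensions can be taken in $W$, and $W$ is dense in $C(Z)$.

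A diagonal argument shows that the infimum is attained, and that $E$ is lower semicontinuous under uniform convergence. Suppose that $w$ attains it, that $w'$ also converges to $u$, and that $\phi\in W$ has values in $[0,1]$. By the chain rule,
\[
\G[\phi w'+(1-\phi)w]\le\phi\,\G[w']+(1-\phi)\G[w].
\]
Hence $\int\phi\,d\G[w]\le\int\phi\,d\G[w']$, and so $\G[w]\le\G[w']$. We write $\G(u)=|du|^Qm$ for this least measure.

The chain rule, equivariance and Lemma~\ref{fields}(3) pass to $\G(u)$. The measure $\G(u)$ vanishes on each level set of $u$: flatten $u$ near that level and use lower semicontinuity. In particular $\G(u)$ has no atoms and depends locally on $u$. Applying the chain rule to $F$ and to its local inverses gives $\G(F\circ u)=|F'(u)|^Q\G(u)$. Straightening a minimizing field shows that \eqref{L} holds for monotone $u\in W$.

Call $u\in W$ \emph{harmonic} in an open set $U$ if it is monotone there and has a minimizing field whose mass cannot be lowered by a change on a compact subset of $U$.

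\begin{lem}\label{approx}
Every nonconstant $u_0\in W$ is a uniform limit of functions $u\in W$ with $E(u)\le E(u_0)$, each of which is monotone in all sufficiently small open sets and is harmonic off a closed set $A$ with $\G(u)(A)=0$.
\end{lem}

\begin{proof}
Let $\delta$ be small. Let $F$ be $1$-Lipschitz, within $\delta$ of the identity, and constant near each multiple of $\delta$ in the range of $u_0$. Cover $u_0^{-1}(\delta\Z)$ by a finite union $A$ of closed balls, so small that $F\circ w_i$ is constant on each of them, with a value independent of $i$. Here $w$ is a minimizing field for $u_0$.

Among the functions with these values on $A$, choose $v_i$ minimizing $E_{p_i}$ up to $1$, and straighten it off $A$. By Lemma~\ref{equicont}, the $v_i$ converge to some $u$. By the maximum principle, $|u-u_0|\le3\delta$.

Any field converging to $u$ can be given the prescribed values on $A$, by composing it with a function whose Lipschitz constant is close to $1$. So $(v_i)$ is minimizing, and $u$ is harmonic off $A$. Since $u(A)$ is finite, $\G(u)(A)=0$.
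\end{proof}

Let $D(u;U)$ be the supremum of $E(u)-E(v)$ over the $v\in W$ that agree with $u$ off a compact subset of $U^\circ$. It vanishes if $u$ is harmonic in $U^\circ$.

\begin{lem}\label{cacc}
Let $u\in W$ and $l\in\R$.\newline
\textup{(1)} If $\zeta\in W$ has values in $[0,1]$ and is supported in $U^\circ$, then
\[
\int\zeta^Qd\G(u)\le C\int|u-l|^Qd\G(\zeta)+D(u;U).
\]
\textup{(2)} If $I$ and $2I$ are regular and $D=D(u;6I)$, then
\[
\G(u)\big(I\cap\{|u-l|<t\}\big)\lesssim t\big(\osc(u;4I)^Q+D\big)^{1-1/Q}+t^Q+D .
\]
\textup{(3)} For disjoint sets $U_j$, the sum $\sum D(u;U_j)$ tends to zero with their largest diameter.
\end{lem}

\begin{proof}
(1) For $v=u-\zeta^Q(u-l)$, convexity gives
\[
|dv|^Q\le(1-\zeta^Q)|du|^Q+Q^Q|u-l|^Q|d\zeta|^Q .
\]

(2) Let $\zeta$ be a bump for $I$. Choose $F$ with $|F|\le2t$, $0\le F'\le1$, and $F'=1$ on $[-t,t]$. For $v=u-\zeta F(u-l)$ we have $|dv|\le(1-\zeta F')|du|+2t|d\zeta|$. Apply Minkowski's inequality on $2I$, and bound $\G(u)(2I)$ by (1).

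(3) Truncate nearly optimal competitors to the range of $u$ on $U_j$, and make all the changes at once. The result is uniformly close to $u$, so lower semicontinuity applies.
\end{proof}

We use the standard theory of the Euclidean $p$-Laplace equation, uniformly for $p\in[k,k+1]$. This consists of the comparison and Harnack principles~\cite{HKM}, interior $C^{1,\beta}$ estimates~\cite{Tol}, and Schauder estimates where the gradient does not vanish.

\begin{lem}\label{euclid}
Let $\mu(I)\le\mu$, where $\mu\ge e^{-R/2}$ is small. If $u$ is harmonic in $(4I)^\circ$ and $\osc(u;4I)\le1$, then $|u-h|\lesssim\mu^c$ on $\frac12I$ for some Euclidean $Q$-harmonic function $h$.
\end{lem}

\begin{proof}
Lemma~\ref{cacc}(1) gives $\G(u)(2I)\lesssim1$. So a straightened minimizing field is tame, by \eqref{L}. For small cubes $J$ of side $\ge C\mu$ we also have
\[
\G(u)(J)\lesssim\osc(u;2J)^Q\lesssim\G(u)(4J\setminus J).
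\]
Iterating gives $\osc(u;J)\lesssim s(J)^\beta$ for an absolute $\beta\in(0,1)$.

Let $r$ be so small a power of $\mu$ that the errors $\e r^{-C}$ below are at most $r$. Put $d=r^{\beta/2}$ and $v=\tilde u_r$, so that $|v-u|\lesssim r^\beta$. Choose $t\in[1,\frac54]$ such that the shell $(t+3d)I\setminus(t-d)I$ has mass $O(d)$ for both $\G(u)$ and $|\nabla v|^Q$. Let $h$ be the $Q$-harmonic replacement of $v$ in $tI$, equal to $v$ outside.

Apply Lemma~\ref{homog}(1) to $h_r$, cut off outside $\frac32I$; its $C^2$ norm is $O(r^{-2})$. Glue the resulting field to that of $u$ across $(t+2d)I\setminus(t+d)I$. There the two differ by $O(r^\beta)$, and the cutoff has energy $O(d^{-Q})$. Harmonicity and Lemma~\ref{homog}(2) give
\[
\cc\int_{tI}|\nabla v|^Q-Cr\le\G(u)\big((t+2d)I\big)\le\cc\int_{tI}|\nabla h|^Q+Cr^c .
\]
By uniform convexity, $\|\nabla v-\nabla h\|_Q\lesssim r^c$. The Poincar\'e inequality, together with the H\"older bounds for $u$ and $h$, gives the uniform estimate.
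\end{proof}

Say that $u$ is \emph{$\eta$-flat on $J$ with slope $\xi\ne0$} if $|u-\ell|\le\eta|\xi|s(J)$ on $4J$ for an affine function $\ell$ with gradient $\xi$.

\begin{lem}\label{flat}
There are absolute $\eta_0,\vartheta\in(0,1)$ with the following property. Let $I$ and $\mu$ be as in Lemma~\ref{euclid}. Let $u$ be harmonic in $(4I)^\circ$ and $\eta$-flat on $I$ with slope $\xi$, where $\eta\le\eta_0$. Then $u$ is $(\eta/2+C\mu^c)$-flat on $\vartheta I$, with a slope $\xi'$ such that $|\xi'-\xi|\lesssim(\eta+\mu^c)|\xi|$.
\end{lem}

\begin{proof}
Normalize $|\xi|=1$. The function $h$ of Lemma~\ref{euclid} is within $\eta+C\mu^c$ of $\ell$, so its gradient is close to $\xi$ on $\frac14I$. There $h-\ell$ solves a uniformly elliptic linear equation with H\"older coefficients. Hence its $C^2$ norm on $\frac18I$ is $O(\eta+\mu^c)$. Take the tangent plane of $h$ at the center, and take $\vartheta$ small.
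\end{proof}

\begin{lem}\label{tail}
Suppose that $u$ is harmonic, with $|u-u(P)|\le1$, on $\{P\}\cup\{|x|>C\}$. Then, for large $r$,
\[
\G(u)\{|x|\ge r\}+\sum_{|x|\ge r}m_x^Q\lesssim e^{-cr}.
\]
\end{lem}

\begin{proof}
Let $s(r)$ be the sum. It is finite by \eqref{sobolev} and \eqref{L}. Apply Lemma~\ref{cacc}(1) with a cutoff that equals $1$ near $P$ and is made from bumps for the cubes $I_x^P$. This gives $\G(u)\{|x|\ge r\}\lesssim s(r-C)-s(r+C)$. By \eqref{sobolev} and \eqref{L} again, $s(r+C')\lesssim s(r-C')-s(r+C')$. Iterate this inequality.
\end{proof}

\section{Flux through parabolic points}\label{sec:flux}

Fix a small absolute constant $\gamma$, to be specified in Lemma~\ref{many}. Call $x\in Y_0$ \emph{active} for $u$ if $u$ is harmonic near $16I_x$ and
\[
\osc(u;2I_x)\ge\gamma\sigma_x>0,\qquad\text{where }\sigma_x=\osc(u;8I_x).
\]

\begin{prop}\label{flux}
There are $c_M>0$ and a function $t(r)\in(0,1)$, depending only on $(M,S)$, with the following property. If $x$ is active for $u$ and far from $o$, there is $P\in\cP$ with $d(x,x_P)\le C_M$ such that, for every $r$ and for $t=t(r)$,
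\[
\G(u)\big\{z\in8I_x:\ |u(z)-u(P)|<t\sigma_x,\ \angle_P(o,z)\ge r\big\}\ge c_Mt\sigma_x^Q .
\]
\end{prop}

The energy of a band of values, divided by its width, is a flux. The point is that the lower bound for this flux does not depend on $r$. We first find a suitably placed sphere, and then study $u$ near it.

\begin{lem}\label{find}
Let $\eta>0$ be absolute, let $\mu(I)\le e^{-R/3}$, and let $\xi\ne0$ be a vector. There is a sphere $\Sigma$, centered at some $y\in I$ and of radius $r\approx e^{-2T}$, with two properties. Its affine hull makes an angle at most $\eta$ with $\xi$. For each cube $J$ centered at $y$ with $r\le s(J)\le1/k$, no other sphere of diameter $\ge e^{-R/4}s(J)$ meets $\La J$.
\end{lem}

\begin{proof}
For each frame, at most one sphere has radius about $1$ and center near $0$. Evaluate on it a fixed rotation invariant cutoff function of the center and radius. This gives a Lipschitz function on the frame bundle. Its mean $\varrho$ is $\gtrsim1/\vol M$, by the bound on the injectivity radius. Multiplying by a cutoff in the angle gives a Lipschitz function with mean $\approx\varrho$.

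Lemma~\ref{equi} now gives two counts. For $r'\le e^{-T}$, there are $O(\varrho r'^{-k})$ spheres of radius about $r'$ centered in $2I$. Each cube of side $Ce^{-T}$ in $I$ contains the centers of $\gtrsim\varrho(e^{-T}/r)^k$ \emph{candidates}, that is, spheres with the required radius and angle.

A sphere of radius $r'$ can violate the second property for a candidate only if $r'\gtrsim e^{-R/4}r$ and the candidate lies within $O(e^{R/4}r')$ of it. By Lemma~\ref{whitney}(1), the spheres with $r'\ge e^{-T}$ rule out a set whose $Ce^{-T}$-neighborhood has volume $O(e^{-kR/12})$. So $\gtrsim\varrho r^{-k}$ candidates remain.

A sphere with $r'\le e^{3R/4}r$ rules out no candidate, since the two planes would be at distance at most $5R/4+C$. Any other sphere rules out $O((e^{R/4}r'/e^Rr)^k)$ candidates, because candidates are $\gtrsim e^Rr$ apart. Summing over $O(T)$ dyadic values of $r'$ gives $O(Te^{-3kR/4}\varrho r^{-k})$. So some candidate survives.
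\end{proof}

In the next lemma $\Sigma$ is the unit sphere of $\{y_k=0\}$, seen in the chart of a large regular cube, and $P$ is the center of the corresponding horoball. The universal cover of $S^k\setminus\Sigma$ is conformal to $\Omega$. The vertical rays that pass far from $\Sigma$ select a lift $x_0\in\Omega$ of $\infty$. We measure $|x|$ from $x_0$.

\begin{lem}\label{model}
Given absolute constants $C_1,c_1$, there are absolute $\eta,c_0>0$ and an absolute function $t(r)$ such that the following holds for large $R$. Suppose that, for $C_1\le s\le1/\eta$, the function $u$ is harmonic near $4sI_0$ and is $(C_1s^{-c_1}+\eta)$-flat on $sI_0$, with slope within $C_1s^{-c_1}+\eta$ of $e_1$. Then, for all $r$ and all $t\le t(r)$,
\[
\G(u)\big\{|u-u(P)|<t,\ |x|\ge r\big\}\ge c_0t .
\]
\end{lem}

\begin{proof}
Normalize $u(P)=0$. The reflection $\iota:y_1\mapsto-y_1$ acts on $\Omega$ as a reflection of the factor $\HH^{n-2}$, and it fixes $x_0$.

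Choose smooth functions $\zeta,\zeta_0$ on the closed ball model of $\HH^{n-2}$, with values in $[0,1]$, supported on the side $y_1>0$ and far from the mirror. Require that $\zeta=1$ near some ideal point, and that $\zeta_0=1$ on a large hyperbolic neighborhood of the support of $\zeta$. Regard both as functions on $\Omega$. Let $\phi$ be the rough extension of $\zeta_0$ made with the cubes $I_x^P$. Since $k>n-3$,
\begin{equation}\label{linear}
\int_{|x|\le r}|\nabla\zeta|^k+\G(\phi)\{|x|\le r\}\lesssim1+r .
\end{equation}
Together with Lemma~\ref{tail}, this gives
\begin{equation}\label{error}
\int_{|x|\ge r}|d\phi||du|^{Q-1}\lesssim e^{-cr}.
\end{equation}

We claim that, after possibly replacing $(u,y_1)$ by $(-u,-y_1)$, there is a smooth nonincreasing $F:\R\to[0,1]$, equal to $1$ near $(-\infty,0]$, such that
\begin{equation}\label{claim}
\int\phi|F'(u)|\,d\G(u)-\int F(u)|d\phi||du|^{Q-1}\ge c_2
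\end{equation}
for an absolute $c_2>0$. Suppose not. Take a sequence of examples with $R\to\infty$ and $\eta\to0$ along which the supremum of the left side has nonpositive upper limit.

{\bf The limit function.}
A downward ray from an outward cube, or over a point $y$ far from $\Sigma$, follows its hyperbolic model until it is at distance about $R$ from $H_P$. So $\pi_P$ converges, in each of these charts, to the conformal map of the model. The cubes $sI_0$ contain $P$, and as $s$ grows they exhaust $\Omega\setminus\{x_0\}$.

Since $Q\to k$, Lemma~\ref{euclid} and conformal invariance show that a subsequence of $u\circ\pi_P^{-1}$ converges locally uniformly to a $k$-harmonic function $U$ on $\Omega\setminus\{x_0\}$. By Lemma~\ref{tail}, $U$ tends to $0$ at infinity, and $\int_{|x|\ge r}(|U|^k+|\nabla U|^k)\lesssim e^{-cr}$.

Near $x_0$ we have $U=y_1+O(|y|^{1-c_1})$, and hence $\nabla U=e_1+O(|y|^{-c_1})$. The function $U_1=U-y_1$ satisfies
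\[
\Delta U_1+(k-2)\partial_1^2U_1=\operatorname{div}N,\qquad|N|\lesssim|\nabla U_1|^2 .
\]
Newtonian potential estimates and interior estimates improve a decay exponent $\beta$ of $\nabla U_1$ to any exponent below $\min(2\beta,k-1)$. Since $k\ge3$, it follows that $U_1$ has a limit at $x_0$. After the change of signs, if necessary, this limit is nonnegative.

Comparison of $U$ with $-U\circ\iota$ gives $U+U\circ\iota\ge0$, so $U\ge0$ on the mirror. By the minimum principle, $U>0$ on the side $y_1>0$.

{\bf Its flux is positive.}
Put $A(s)=\int_{U<s}\zeta^k|\nabla U|^k$ and $X=|\nabla U|^{k-2}\nabla U$. Testing the equation with $\zeta^k\min(U,s)$ gives
\[
A(s)=-\int\min(U,s)\,X\cdot\nabla\zeta^k .
\]
So $A(s)/s$ tends to $a_0=-\int X\cdot\nabla\zeta^k\ge0$ as $s\to0$.

Suppose that $a_0=0$. Then $A(s)=\int(s-U)_+X\cdot\nabla\zeta^k$. Split this integral at $|x|=C\log(1/s)$, and use \eqref{linear} and the exponential decay. We get
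\[
A(s)\lesssim sA(s)^{1-1/k}\log(1/s)^{1/k}+s^k,
\]
so $A(s)\lesssim s^k\log(1/s)$. The Sobolev inequality on $\Omega$, applied to $\zeta\min(U,s)$, then gives
\[
\vol\{\zeta=1,\ U\ge s\}\lesssim\log(1/s).
\]
But by Harnack's inequality, $U$ decays at most exponentially on $\{\zeta=1\}$. That set has exponential volume growth, so the left side grows like a positive power of $1/s$. This contradiction shows that $a_0>0$.

Now let $F$ drop from $1$ to $0$ across $[s,4s]$, with $|F'|\gtrsim1/s$ on $[2s,3s]$. By \eqref{L} on small cubes, the lower limit of the first integral in \eqref{claim} is $\gtrsim(A(3s)-A(2s))/s$. This tends to $a_0$ as $s\to0$. Since $U>0$ on the support of $\phi$, the second integrand eventually vanishes within a radius that tends to infinity as $s\to0$. So the second integral is small by \eqref{error}. This contradicts the choice of the sequence, and proves \eqref{claim}.

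{\bf Moving the flux to the parabolic point.}
Let $\chi\in W$ have values in $[0,1]$, vanish for $|x|\le r$, and equal $1$ near $P$, with $E(\chi)\le C_r$. Let $F_t:\R\to[0,1]$ be supported in $(-t,t)$ and equal to $1$ near $0$, with $|F_t'|\lesssim1/t$.

The function $\phi\cdot(F(u)-\chi F_t(u))$ vanishes near $P$ and near $x_0$, and it belongs to $W$. Adding a small positive multiple of it to $u$ cannot lower the energy. By the chain rule, \eqref{claim} and \eqref{error},
\[
c_2\le\frac Ct\,\G(u)\{|u|<t,\ |x|\ge r\}+Ce^{-cr}+\int_{|u|<t}\phi\,|d\chi||du|^{Q-1}.
\]
The last term is at most $C_rt^{1-1/Q}$, by H\"older's inequality and Lemma~\ref{cacc}(2). It suffices to treat large $r$, and then to take $t$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flux}]
By monotonicity and Lemma~\ref{annulus}, some clear cube $I'\subset4I_x$ has $\osc(u;\frac14I')\gtrsim\sigma_x$. The approximating function of Lemma~\ref{euclid} therefore has gradient $\approx\sigma_x$ at some point of $\frac14I'$. So $u$ is $\eta_0$-flat, with slope $\approx\sigma_x$, on a subcube of absolute size.

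Apply Lemma~\ref{flat} until the side has shrunk by a factor of about $e^{R/10}$. We reach a cube $I$ with $\mu(I)\le e^{-R/3}$ on which $u$ is $e^{-cR}$-flat, with some slope $\xi$. Take $\Sigma$, $y$ and $r$ from Lemma~\ref{find}.

Continue to apply Lemma~\ref{flat}, now on cubes centered at $y$ with axes adapted to $\Sigma$. At side $s\ge Cr$ we have $\mu\lesssim e^{-R/4}+r/s$, and there are $O(T)$ steps. So the flatness, and the total relative change of slope, are
\[
O\big(Te^{-cR}+(r/s)^c\big).
\]
After rescaling space by $r$ and $u$ by $|\xi|r\approx_M\sigma_x$, the hypotheses of Lemma~\ref{model} hold.

The horoball $H_P$ is within distance $C_M$ of $x$, and the ray from $o$ to $P$ passes near $x$. So $d(x,x_P)$ and the distance from $x_0$ to $\pi_Po$ are at most $C_M$. The proposition follows.
\end{proof}

\section{Bounding the distortion of energy}\label{sec:count}

\begin{prop}\label{uniform}
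There is $\lambda_0$ such that $E(u\circ f^{-1})\le\lambda_0E(u)$ for all $u\in W$ and all $f\in\QI(G)$.
\end{prop}

The proof compares an upper count with a lower count.

\begin{lem}\label{few}
Let $u\in W$ be monotone in all small open sets. After finitely many parabolic points are omitted, for every $\tau>0$,
\[
\#\{P:\osc(u;4J_P)>\tau\}\lesssim E(u)\tau^{-Q}.
\]
\end{lem}

\begin{proof}
Take finitely many such points, and order them by decreasing $d(o,x_P)$. The points $x_P$ are at least $R$ apart. So if $P'$ precedes $P$ and $100J_{P'}$ meets $100J_P$, then $100J_{P'}$ is tiny in the coordinates of $J_P$, by Lemma~\ref{charts}(2).

Add the sets $50J_P$ in order. Let $K_P$ be the component of their union that contains $50J_P$ at the moment it is added. The earlier components that it absorbs are its \emph{children}. By induction $K_P\subset100J_P$, and each child is tiny.

In the resulting forest at least half of the vertices have at most one child. For such a vertex $P$, one of the annuli $8J_P\setminus4J_P$ and $32J_P\setminus16J_P$ misses all the earlier sets. The annuli chosen in this way are disjoint. Each has mass $\gtrsim\tau^Q$ by \eqref{L}.
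\end{proof}

\begin{lem}\label{many}
Let $u$ be as in Lemma~\ref{approx}. For large $N$ there is a set $X_N$ of at most $e^{C_MN}$ active points in $B(o,N)$, with $O(1)$ in each unit ball, such that $\sum_{X_N}\sigma_x^Q\gtrsim NE(u)$.
\end{lem}

\begin{proof}
Take a fine net in $Y_0$ of absolute mesh, and add the points $x_P$. Let $X$ consist of its points within distance $N$ of $o$ in the path metric of $Y_0$ for which $16I_x$ is defined and misses $A$. Each point of $Z$ lies in $O(N)$ of the cubes $16I_x$. So \eqref{L} gives
\begin{equation}\label{above}
\sum_X\sigma_x^Q\lesssim NE(u).
\end{equation}

Choose a compact set $Z'\subset Z\setminus(A\cup\cP)$ with $\G(u)(Z')\ge E(u)/2$. For $z\in Z'$ take the ray from $o$ to $z$. Replace each excursion into a horoball $H_P$ by a path in $\partial H_P$ of length $O(1+\angle_P(o,z))$. Following the resulting path for time $N-C$ gives
\[
N-C_u\lesssim\#\{x\in X:z\in I_x\}+\sum_{x_P\in X,\ z\in J_P}\angle_P(o,z).
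\]
The constant $C_u$ accounts for the finitely many $x$ such that $16I_x$ is undefined, or meets both $Z'$ and $A$.

Integrate over $Z'$. By Lemmas~\ref{cacc}(1) and~\ref{tail},
\[
\G(u)(I_x)\lesssim\osc(u;2I_x)^Q,\qquad
\int_{J_P}\angle_P(o,z)\,d\G(u)\lesssim\osc(u;2J_P)^Q .
\]
Hence $\sum_X\osc(u;2I_x)^Q\gtrsim NE(u)$. By \eqref{above}, the inactive points contribute at most half of this, if $\gamma$ is a small absolute constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Fix $f$. Put $u'=u\circ f^{-1}$ and $\G'(u)=f^{-1}_*\G(u')$. Let $\lambda$ be the least number such that $\G'(u)\le\lambda\G(u)$ for all $u$. It is finite by Lemma~\ref{fields}(3). We bound it independently of $f$, and we may assume that it is large.

Rays with $\angle_P(o,z)$ large go deep into $H_P$. So there is $r=r(f)$ such that $f$ maps $\{\angle_P(o,\cdot)\ge r\}$ into $J_{fP}$, for all but finitely many $P$. Put $t=t(r)$, and let $\delta$ be a small absolute multiple of $t$.

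{\bf A nearly extremal function.}
By the minimality of $\lambda$ and the density of $W$, there are $v\in W$ and $0\le\phi\in W$ for which $\int\phi^Qd(\lambda\G(v)-\G'(v))$ is an arbitrarily small fraction of $\int\phi^Qd\G(v)>0$.

The energy measure of $j^{-1}\phi\sin(jv)$ differs from $\phi^Q|\cos jv|^Q\G(v)$ by a measure whose norm tends to zero as $j\to\infty$. The same holds for $\G'$, and with sine and cosine exchanged. So one of these functions $u$ satisfies
\begin{equation}\label{extremal}
\lambda E(u)-E(u')<\delta E(u).
\end{equation}
By lower semicontinuity, \eqref{extremal} persists for close approximations as in Lemma~\ref{approx}. So we may assume that $u$ is as in that lemma, and that $|u|\le1$.

{\bf Discarding exceptional points.}
Take $X_N$ from Lemma~\ref{many}, without the finitely many points excluded above or in Lemma~\ref{few}. For $x\in X_N$ let $P=P(x)$ be given by Proposition~\ref{flux}. The map $x\mapsto P(x)$ has multiplicity at most $C_M$. We discard three kinds of points.

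First, discard those with $\sigma_x<e^{-C_MN}$. For large $C_M$, their contribution to $\sum\sigma_x^Q$ tends to zero.

Second, discard those with $(\lambda\G(u)-\G'(u))(8I_x)>t\sigma_x^Q$. The cubes have overlap $O(N)$, so by \eqref{extremal} these points contribute $O(N\delta E(u)/t)$.

Third, discard those with $D(u';6J_{fP})>t\sigma_x^Q$. If two of the cubes $6J_{fP}$ meet, the corresponding points $x$ lie within distance $C_f$ of a common ray from $o$. So each cube meets $O_f(N)$ cubes that come from points no farther from $o$. Hence the cubes split into $O_f(N)$ disjoint families. Only finitely many of them exceed any given diameter. By Lemma~\ref{cacc}(3), these points contribute $o(N)$.

For large $N$, the remaining points still satisfy $\sum\sigma_x^Q\gtrsim NE(u)$.

{\bf The two counts.}
Let $x$ be a remaining point, and write $\sigma=\sigma_x$ and $\omega=\osc(u';4J_{fP})$. The map $f$ sends the set in Proposition~\ref{flux} into $J_{fP}\cap\{|u'-u(P)|<t\sigma\}$. So Lemma~\ref{cacc}(2) gives
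\[
(\lambda c_M-1)\,t\sigma^Q\lesssim t\sigma(\omega^Q+t\sigma^Q)^{1-1/Q}+t^Q\sigma^Q+t\sigma^Q .
\]
Divide by $t\sigma$. This removes $t$, and with it the dependence on $f$. Since $\lambda$ is large,
\[
\omega\gtrsim_M\lambda^{1/(Q-1)}\sigma .
\]

The numbers $\sigma_x$ lie in $O_M(N)$ dyadic intervals. So for some $\tau$ there are $\gtrsim_ME(u)\tau^{-Q}$ distinct points $P(x)$ with $\sigma_x\ge\tau$. Lemma~\ref{few}, applied to $u'$, gives
\[
E(u)\tau^{-Q}\lesssim_ME(u')\big(\lambda^{1/(Q-1)}\tau\big)^{-Q}\le\lambda^{-1/(Q-1)}E(u)\tau^{-Q}.
\]
Thus $\lambda\le C_M$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\begin{lem}\label{control}
For each $r$ there is $r'$ such that, for all $f\in\QI(G)$,\newline
\textup{(1)} $\angle_P(z,z')\le r$ implies $\angle_{fP}(fz,fz')\le r'$;\newline
\textup{(2)} if $\partial H_P$ and $\partial H_{P'}$ are within distance $r$ in $Y_0$, then $\partial H_{fP}$ and $\partial H_{fP'}$ are within distance $r'$ in $Y_0$.
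\end{lem}

\begin{proof}
(1) Join $z$ to $z'$ by a path $K$ that projects to a segment of $\Omega$. Some $u\in W$ with $E(u)\le C_r$ equals $1$ on $K$ and $0$ at $P$. Straighten $u\circ f^{-1}$ off $fK\cup\{fP\}$, and call the result $v$. Then $E(v)\le\lambda_0C_r$.

If $\pi_{fP}(fK)$ has large diameter, then $v$ is monotone in the double of every outward cube at $fP$. By \eqref{L}, and by \eqref{sobolev} with no cutoff, only $O(E(v))$ of these cubes meet $fK$. This bounds the diameter.

(2) We first show that the functions with $v(P)=0$ and $v(P')=1$ have energy bounded below. Otherwise, take a sequence of them with energy tending to zero. Truncate them to $[0,1]$ and straighten them off $\{P,P'\}$. The set $Z\setminus\cP$ is connected. So by \eqref{L} a subsequence tends to one constant $l$ on all the regular cubes whose doubles miss $P$ and $P'$. Replace the values on a fixed finite part of the net at $P$ by $l$, and apply the Sobolev inequality on that net. This gives $l=0$. In the same way $l=1$, a contradiction.

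There are finitely many $G$-orbits of pairs as in (2), so the lower bound is uniform. By Proposition~\ref{uniform}, it holds, divided by $\lambda_0$, for the pair $fP,fP'$.

Suppose that the geodesic from $fP$ to $fP'$ spends a large time $N$ in $Y_0$. Frames along it give $\gtrsim N$ nested regular cubes that contain $fP'$, with disjoint annuli $2I\setminus I^\circ$ and with doubles that miss $fP$. The average of their bumps has energy $O(N^{1-Q})$. So $N$ is bounded.

The angles $\angle_{P''}(P,P')$ are bounded in terms of $r$. By (1), every excursion of the geodesic into a third horoball can therefore be replaced by a path of bounded length in $Y_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a large $r$. Let $\mathcal V$ be the $\QI(G)$-orbit of the set of ordered pairs $P\ne P'$ whose horospheres are within distance $r$ in $Y_0$. By Lemma~\ref{control}, $G$ has finitely many orbits in $\mathcal V$.

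The \emph{position} of $(P,P')$ is the point where the geodesic from $P$ to $P'$ leaves $H_P$. Join two vertices if their positions are within a fixed large distance, and add all $\QI(G)$-translates of these edges. For each edge, Lemma~\ref{control} bounds the distances and angles among the parabolic points involved. So the positions of its ends are at bounded distance.

We have obtained a connected, locally finite graph. The group $\QI(G)$ acts faithfully on it, and $G$ acts properly and cocompactly.

A vertex stabilizer is represented by quasi-isometries with uniform constants that move $o$ a bounded distance. So its closure $\mathcal K$ in the homeomorphism group of $Z$ is compact. It has finite orbits on the dense set $\cP$, so it is profinite. By \eqref{qi} and Fatou's lemma, $\mathcal K$ distorts $E_{k+1}$ by a bounded factor.

Suppose that $\mathcal K$ is infinite. A compact group that acts faithfully on a connected manifold, and is not a Lie group, contains a copy of the $\ell$-adic integers $\Z_\ell$; see \cite[Section 1]{Par}. Yang's theorem~\cite{Yan} says that $Z/\Z_\ell$ has cohomological dimension $k+2$.

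On the other hand, functions of finite $E_{k+1}$ are dense in $C(Z)$. By averaging, the invariant ones are dense in $C(Z/\Z_\ell)$. So $Z/\Z_\ell$ is an inverse limit of images of $Z$ under finite tuples of such functions. By \eqref{null}, these images have zero Hausdorff $(k+1)$-measure, and hence dimension at most $k$. Thus $\dim Z/\Z_\ell\le k$, a contradiction.

So vertex stabilizers are finite, which proves (1).

Let $G_0\le G$ be a finite index normal subgroup of $\QI(G)$. Each $f\in\QI(G)$ induces an automorphism $\varphi$ of $G_0$ by conjugation. The quasi-isometry $f^{-1}\varphi$ centralizes $G_0$. So it fixes $\cP$ pointwise and is trivial. This proves (2).

Finally, a finitely generated group quasi-isometric to $G$ has a proper cobounded quasi-action on $G$ with uniform constants. The induced action on the graph is proper and cocompact. So the group maps to $\QI(G)$ with finite kernel and with image of finite index. This proves (3).
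\end{proof}

\appendix

\section{Effective equidistribution}\label{app:equi}

\begin{proof}[Proof of Lemma~\ref{equi}]
The frame bundle of $M$ is $\pi_1(M)\backslash SO_0(n,1)$. Take the direct sum of the representations on functions of mean zero, over all $M$ with $\lambda_1\ge a$. It has no almost invariant vectors: smoothing such vectors and averaging them over $SO(n)$ would contradict the bound on $\lambda_1$.

A unitary representation of $SO_0(n,1)$ without almost invariant vectors has matrix coefficients that decay exponentially, with constants given by Sobolev norms; see \cite[Section 2.4]{KM}. So the frame flows mix exponentially, with absolute constants for the unnormalized Haar measure.

Now use the thickening argument of \cite{KM}. Thicken the horospherical cube by $\rho$ in the directions that do not expand, and smooth both its indicator function and $\phi$ at scale $\rho$. The bound on the injectivity radius controls the multiplicity of the thickened cube. For cubes $J(y)$ of side $e^{-t}$, the error is
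\[
O\big(\rho+\rho^{-C}(\vol M)^{1/2}e^{-ct}\big)\big(\sup|\phi|+\operatorname{Lip}\phi\big).
\]
Take $\rho$ to be a small power of $e^{-t}$.
\end{proof}

\section{Congruence covers}\label{app:covers}

\begin{proof}[Proof of Corollary~\ref{covers}]
Let $\Delta<SO_0(n,1)$ be the orientation preserving subgroup of $\pi_1(M_0)$. By local rigidity we may assume that its entries lie in $\mathcal O_F[1/N]$ for a number field $F$. For a prime $q\nmid N$, let $\Delta(q)$ be the kernel of reduction modulo $q$, and put $M_q=\Delta(q)\backslash\HH^n$. Then $\log\vol M_q=O(\log q)$, and the injectivity radii are bounded below. In this proof constants depend on $M_0$ and $S_0$.

After restriction of scalars to $\mathbb Q$, the Zariski closure of $\Delta$ has semisimple identity component, since it projects onto each Galois conjugate of $SO_{n+1}$. Salehi Golsefidy and Varj\'u~\cite{SV} proved that the reductions, modulo large primes, of a finitely generated subgroup of $GL_d(\mathbb Q)$ form expanders whenever the identity component of its Zariski closure is perfect. By~\cite{Bro}, $\lambda_1(M_q)$ is therefore bounded below.

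Let $H$ be a plane covering $S_0$, and let $\Pi$ be the orthogonal projection onto its span in $\R^{n,1}$. This span is generated by attracting eigenvectors of elements of the stabilizer of $H$. So $\Pi$ has algebraic entries.

Suppose that $\gamma\in\Delta(q)$, $\gamma H\ne H$ and $d(H,\gamma H)=D$. The stabilizer of $H$ acts cocompactly on $H$. So $\gamma=h_1gh_2$, where $h_1,h_2\in\Delta$ stabilize $H$ and $g$ has word length $O(1+D)$. The matrix $g\Pi-\Pi g$ is nonzero and vanishes modulo $q$. Its entries have height at most $e^{O(1+D)}$. Taking norms gives $1+D\ge c\log q$.

Hence $S_q$ is embedded for large $q$, with normal injectivity radius at least $c'\log q$. Theorem~\ref{main} applies.
\end{proof}

\end{document}
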